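\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wh}{\widehat}

\title{A Sum Product Estimate Beyond 4/3 for Small Subsets of Prime Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Fix a prime $p$ and a set $A$ in the field $\F_p$. Its sum set and product set are
$$A+A=\{a+b: a,b\in A\},\qquad AA=\{ab: a,b\in A\}.$$
Since [BKT], one has looked for the largest $\theta$ for which
$$\max(|A+A|,|AA|)\gtrapprox |A|^{\theta}$$
whenever $|A|$ is below a suitable power of $p$. For $|A|<p^{1/2}$, Garaev [G1] obtained
$\theta=\frac{15}{14}$, and Katz and Shen [KS] obtained $\frac{14}{13}$. Incidence theorems
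later gave $\frac65$ [RRS] and $\frac54$ [MS]. This year Lewko [L], and independently Miao and
Xie [MX], proved the Szemer\'edi--Trotter theorem in $\F_p^2$. Lewko deduced every exponent
below $\frac{52}{41}$ for $|A|\le p^{41/71}$, and every exponent below
$\frac{49}{38}=1.289\ldots$ for $|A|\le p^{1/3}$. For real numbers, arguments using the order
give Solymosi's $\frac43$ [So2], and the latest of its refinements, by Jia and Shen [JS], gives
$1.338794$.

We show that
$$\max(|A+A|,|AA|)\gtrsim |A|^{1.341}\qquad\text{whenever } |A|\le p^{1/1000}.$$
The exponent rises to $1.3418$ for a smaller power of $p$; see Theorem 2.1. The idea is to
apply Lewko's theorem to Fourier transforms as well as to sets. In this way we estimate the
number of solutions of $a_1+a_2+a_3=a_4+a_5+a_6$ twice. A small product set forces this number
to be small. On the other hand, it must be large if the multiplicative energy comes close to
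Solymosi's bound $|A+A|^2$.

The statement one would really like is $\theta=\frac32$ for all $|A|<p^{1/2}$, which would be
best possible by an example in [G2]. We fall short of it both in the exponent and in the range.
The high root of $p$ comes from the pigeonholing in Lemma 1.8.

\section{Preliminaries}

Removing $0$ changes nothing of substance, so we take $A\subset\F_p^*$. We put $N=|A|$, which
we may suppose large. We fix an integer $J\ge1$ and assume throughout that
\begin{equation}\label{range}
N^{6J+6}\le p.
\end{equation}
The notation $X\lesssim Y$ stands for $X\le CY$, and $X\lessapprox Y$ stands for
$X\le C(\log N)^CY$, with $C$ depending at most on $J$.

For a function $f$ on $\F_p$ we write $\wh f(\xi)=\sum_x f(x)e^{-2\pi i x\xi/p}$. Convolutions,
inner products and the norms $\|f\|_q$ use counting measure. The norms $\|\wh f\|_{L^q}$ use
the uniform probability measure. Thus $\|f\|_2=\|\wh f\|_{L^2}$, and the Hausdorff--Young
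inequality reads $\|f\|_3\le\|\wh f\|_{L^{3/2}}$. Note that $\|\wh f\|_{L^6}^3=\|f*f*f\|_2$ is
monotone in $f\ge0$. We write $r_B(x)$ for the number of representations of $x$ as a difference
of two elements of $B$.

The first lemma is Lewko's incidence theorem [L, Theorem 1].

\begin{lemma}
The number of incidences between $m$ points and $n$ lines in $\F_p^2$ is at most
$$3(mn)^{2/3}+m+n+\frac{2mn}{p}.$$
\end{lemma}

From now on a \emph{line} means a line $y=ux+v$ with slope $u\neq0$. Of the next three
consequences, the second is the familiar count of collinear triples (compare [ER]). The third
also uses the second moment calculation that underlies Vinh's incidence bound [V].

\begin{corollary}
Let $X,Y\subset\F_p$ be nonempty, let $m=|X||Y|$, and let $n(\ell)=|\ell\cap(X\times Y)|$.
If $m\le p$, then for every $R\subset\F_p^*$,
\begin{align}
\sum_{\ell\text{ with slope in }R} n(\ell)^3&\lesssim m^2\log(2m)+|R|m,\label{cube}\\
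\sum_\ell n(\ell)(n(\ell)-1)(n(\ell)-2)&\lesssim m^2\log(2m).\label{triples}
\end{align}
With no restriction on $m$,
\begin{equation}\label{dense}
\sum_\ell\Big|n(\ell)-\frac mp\Big|^3\lesssim m^2\log\frac{2p^2}{m}+pm.
\end{equation}
\end{corollary}

\begin{proof}
Always $n(\ell)\le\sqrt m$. Put $k_0=\max(4,8m/p)$. By Lemma 1.1, for $k_0\le k\le\sqrt m$ the
number of lines with $n(\ell)\ge k$ is $\lesssim m^2/k^3+m/k\lesssim m^2/k^3$. So each dyadic
range of $n(\ell)$ between $k_0$ and $\sqrt m$ contributes $O(m^2)$ to each of the three sums.
This accounts for the logarithmic terms.

Consider the lines with $n(\ell)<k_0$. If $m\le p$ then $k_0\le8$. For \eqref{cube} we use that
$n(\ell)$ sums to $m$ over each parallel class, and for \eqref{triples} we use
$\sum_\ell n(\ell)(n(\ell)-1)\le m^2$. For \eqref{dense}, the same two facts, applied to all
$p^2$ nonvertical lines, give $\sum_\ell(n(\ell)-m/p)^2\le pm$. We multiply this by the bound
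$|n(\ell)-m/p|\le k_0$.
\end{proof}

Since \eqref{dense} allows dense sets, it can be applied to the level sets of a Fourier
transform. For a real function $f$ and $u\ne0$, define
$$f^u(x)=f(x)f(ux)\quad(x\neq0),\qquad f^u(0)=0.$$

\begin{lemma}
Let $2\le M\le p^{1/3}$, and let $f$ be a real function with
\begin{equation}\label{sup}
\|\wh f\|_{L^\infty}\le M\|\wh f\|_{L^{3/2}}.
\end{equation}
Then
$$\sum_{u\ne0}\|\wh{f^u}\|_{L^3}^3\lesssim(\log M)^7\|\wh f\|_{L^{3/2}}^6.$$
\end{lemma}

\begin{proof}
Normalize $\|\wh f\|_{L^{3/2}}=1$. Consider the bilinear expression
$$\mathcal R(F,G)(u,v)=\frac1p\sum_{\eta-u\xi=v}F(\xi)G(\eta)-\frac1{p^2}\sum_{\xi,\eta}F(\xi)G(\eta),$$
measured in the norm $\|\mathcal R\|=(p^{-1}\sum_{u\ne0}\sum_v|\mathcal R(u,v)|^3)^{1/3}$.
Fourier inversion gives $\wh{f^u}(v)=\mathcal R(\overline{\wh f},\wh f)(u,v)$, the subtracted
term being $f(0)^2$. After splitting into real and imaginary, positive and negative parts, it is
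enough to bound $\|\mathcal R(F,G)\|$ for $0\le F,G\le|\wh f|$.

For $0<\alpha,\alpha'\le M$ let $X=\{F>\alpha\}$ and $Y=\{G>\alpha'\}$. Then
$$\frac{|X||Y|}{p^2}\le\sigma:=\big(\min(1,1/\alpha)\min(1,1/\alpha')\big)^{3/2},$$
and $\sigma\ge M^{-3}\ge1/p$. Since $\sigma^2\log(2/\sigma)$ increases on $(0,1]$,
\eqref{dense} gives
$$\|\mathcal R(1_X,1_Y)\|^3\lesssim\sigma^2\log\frac2\sigma+\frac\sigma p\lesssim\sigma^2\log M.$$
Take cube roots and integrate over $\alpha,\alpha'\in(0,M]$. By Minkowski's inequality,
$\|\mathcal R(F,G)\|\lesssim(\log M)^{7/3}$.
\end{proof}

For real functions $f,g$ and $z\neq0,1$, put
$$w_{f,g}(z)=\sum_{x\ne0}f(x)f(zx)g((1-z)x).$$
Expanding the square with variables $x$ and $ux$, and setting $y=zx$, we find
\begin{equation}\label{identity}
\sum_{z\ne0,1}w_{f,g}(z)^2=\sum_{u\ne0}\sum_{x,y}f^u(x)f^u(y)g^u(x-y).
\end{equation}

\begin{corollary}
If $2\le M\le p^{1/3}$ and both $f$ and $g$ satisfy \eqref{sup}, then
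$$\sum_{z\ne0,1}w_{f,g}(z)^2\lesssim(\log M)^7\|\wh f\|_{L^{3/2}}^4\|\wh g\|_{L^{3/2}}^2.$$
\end{corollary}

\begin{proof}
By Parseval and H\"older, the inner sum on the right of \eqref{identity} is at most
$\|\wh{f^u}\|_{L^3}^2\|\wh{g^u}\|_{L^3}$. Apply H\"older in $u$, and then Lemma 1.3.
\end{proof}

We next quote [JS, Theorem 2], a result about arbitrary abelian groups, written here for
$\F_p^*$. The exponent there is $\beta_*=1.70174\ldots$, and we fix
$$\beta=1.70175.$$

\begin{lemma}
If $U\subset A$ is nonempty and $|UU|\le K|U|$, then there is a nonempty $T\subset\F_p^*$ with
$$\sum_{u\ne0}|U\cap uT|^3\gtrapprox K^{-\beta}|U|^2|T|^2.$$
\end{lemma}

In the language of Bloom [B], who obtained every exponent above $\frac{19}{11}$, this is a
lower bound for the multiplicative control of $U$. We turn it into an upper bound for an
additive sixth moment. The use of traces is in the spirit of Shkredov's eigenvalue method
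[Sh1]. For related sixth moment bounds over the reals, see [CDW].

\begin{lemma}
Let $U\subset A$ and $T\subset\F_p^*$ be nonempty, and let $Q=\sum_{u\ne0}|U\cap uT|^3$. Then
there is a nonempty $U'\subset U$ with
$$\|\wh{1_{U'}}\|_{L^6}^6\lessapprox|U'|^6\frac{|T|^2}{Q}.$$
\end{lemma}

\begin{proof}
Since $\sum_u|U\cap uT|=|U||T|$, we have $Q\le N^3|T|$ and $Q\le N^2|T|^2$. If $Q\le|T|^2$, a
single point serves as $U'$. So we may assume $|T|\le N^3$, and then $|T|^2\le p$.

Choose $k\ge1$ and $\Lambda\subset\F_p^*$ so that $k\le|U\cap uT|<2k$ for $u\in\Lambda$ and
$|\Lambda|k^3\gtrapprox Q$. Let $\mu_u$ be the uniform probability measure on $U\cap uT$, and
let $\mu$ be the average of the $\mu_u$ over $\Lambda$. We first show that
\begin{equation}\label{mu}
\|\wh\mu\|_{L^6}^6\lessapprox|T|^2/Q.
\end{equation}
Each point lies in at most $|T|$ of the sets $uT$, so
$\|\mu\|_2^2\le\|\mu\|_\infty\le|T|/(|\Lambda|k)$. Hence the frequencies with $|\wh\mu|^2<2/k$
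contribute at most $4|T|/(|\Lambda|k^3)$ to \eqref{mu}, which is acceptable. For
$2/k\le\alpha\le1$ let $\Omega=\{|\wh\mu|^2\ge\alpha\}$ and $\sigma=|\Omega|/p$. It remains to
prove
\begin{equation}\label{level}
\alpha^3\sigma\lessapprox|T|^2/Q,
\end{equation}
and for this we may assume $\sigma\ge N^{-2}$.

Define $\Phi$ by $\wh\Phi=1_\Omega$. It is real and even, and $\Phi(0)=\|\Phi\|_2^2=\sigma$.
For $u\ne0$ let $H_u$ be the symmetric matrix indexed by $T$ with entries $\Phi(u(x-y))$ off
the diagonal and zeros on the diagonal. The matrix $H_u+\sigma I$ has quadratic form
$$v\longmapsto\frac1p\sum_{\xi\in\Omega}\Big|\sum_{x\in T}v(x)e^{-2\pi iux\xi/p}\Big|^2.$$
So every eigenvalue $\lambda$ of $H_u$ is at least $-\sigma$, and satisfies
$\lambda^3+\sigma\lambda^2\ge0$. The largest eigenvalue $\lambda_u$ is nonnegative, because
$\tr H_u=0$. Therefore
\begin{equation}\label{trace}
0\le\lambda_u^3\le\tr H_u^3+\sigma\tr H_u^2.
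\end{equation}
For $u\in\Lambda$, the vector $v(x)=\mu_u(ux)$ has $\|v\|_2^2\le1/k$, which gives
$\lambda_u+\sigma\ge kp^{-1}\sum_{\Omega}|\wh{\mu_u}|^2$. The average of $|\wh{\mu_u}|^2$ is at
least $|\wh\mu|^2$. So the average of $\lambda_u$ over $\Lambda$ is at least
$k\alpha\sigma-\sigma\ge k\alpha\sigma/2$.

Now we sum \eqref{trace} over all $u\ne0$. Clearly $\sum_u\tr H_u^2\le|T|^2\sigma$. Let $c(z)$
count the triples of distinct elements $x,y,y'\in T$ with $x-y'=z(x-y)$. Then
$$\sum_{u\ne0}\tr H_u^3=\sum_{z\ne0,1}c(z)w_{\Phi,\Phi}(z).$$
Two triples with the same $z$ are the coordinates of three distinct points of $T\times T$ on a
line. Hence $\sum_zc(z)^2\lessapprox|T|^4$ by \eqref{triples}. Also
$\|\wh\Phi\|_{L^{3/2}}=\sigma^{2/3}$, so Corollary 1.4 with $M=N^2$ gives
$\sum_zw_{\Phi,\Phi}(z)^2\lessapprox\sigma^4$. By Cauchy--Schwarz,
$$|\Lambda|(k\alpha\sigma)^3\lesssim\sum_{u\neq0}\lambda_u^3\lessapprox|T|^2\sigma^2.$$
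This proves \eqref{level}, and summing over dyadic $\alpha$ proves \eqref{mu}.

The points with $\mu\ge1/(2N)$ carry at least half the mass of $\mu$. So some dyadic level set
$U'$ of $\mu$ satisfies $1_{U'}/|U'|\lessapprox\mu$, and monotonicity completes the proof.
\end{proof}

\begin{corollary}
There is $A_1\subset A$ with $|A_1|\ge N/2$ and
$$\|\wh{1_{A_1}}\|_{L^6}^6\lessapprox|AA|^\beta N^{4-\beta}.$$
\end{corollary}

\begin{proof}
By Lemmas 1.5 and 1.6, every $U\subset A$ with $|U|\ge N/2$ contains a nonempty $U'$ with
$$\|\wh{1_{U'}}\|_{L^6}\lessapprox|U'|\big(|AA|^\beta N^{-2-\beta}\big)^{1/6}.$$
Remove such sets from $A$ one after another until their union $A_1$ has at least $N/2$
elements, and use the triangle inequality.
\end{proof}

The last lemma concerns a mixed energy. For $B,D\subset A$ let $D_u=\{x\in D:ux\in D\}$ and
$$\mathcal E(B,D)=\sum_{u\ne0}\ \sum_{x,y\in D_u}r_B(x-y)\,r_B(ux-uy).$$
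Sums of this kind arise from products in the Heisenberg group; see [Sh2]. To apply Corollary 1.4
we want to replace $1_B$ and $1_D$ by nonnegative majorants whose Fourier transforms are small
in $L^3$ and $L^{3/2}$ respectively. The $L^3$ norm is not monotone (see [GR]), so we choose
the majorants by a variational argument. One of them will be only approximately nonnegative.

\begin{lemma}
If $A_1\subset A$ and $|A_1|\ge N/2$, then there are $B,D\subset A_1$ with $|B|,|D|\ge N/8$ and
$$\mathcal E(B,D)\lessapprox N^{4+\frac{2}{3J}}.$$
\end{lemma}

\begin{proof}
Let $n=|A_1|$. For $L\ge n$, let $\mathcal G(L)$ be the set of functions $g\ge0$ on $\F_p$ with
$$\|g\|_1\le L,\qquad\sum_{a\in A_1}\min(g(a),1)\ge\frac n2.$$
This set is compact and convex. Let $m(L)$ be the minimum of $\|\wh g\|_{L^3}$ on it. Since
$1_{A_1}\in\mathcal G(L)$ and $\|\wh g\|_{L^3}\ge\|g\|_2$, we have
$\frac12n^{1/2}\le m(L)\le n^{2/3}$. So there is $L\in\{n,n^2,\dots,n^J\}$ with
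$$m(L)\le2n^{\frac1{6J}}m(nL).$$
Let $g$ be a minimizer in $\mathcal G(L)$, and let $h$ be a minimizer in $\mathcal G(nL)$.
Define real functions $\phi$ and $\rho$ by
$$\wh\phi=\frac{n}{m(nL)^3}\,|\wh h|\,\wh h,\qquad\rho(x)=\sum_yg(y)g(x+y).$$
Then $\omega:=\|\wh\phi\|_{L^{3/2}}=n/m(nL)$ and $\|\wh\rho\|_{L^{3/2}}=m(L)^2$. Put
$$Z=\omega\,m(L)\le2n^{1+\frac1{6J}}.$$
Since $|\wh g|,|\wh h|\le n^{J+1}$, both $\phi$ and $\rho$ satisfy \eqref{sup} with
$M=N^{2J+2}$, which is at most $p^{1/3}$ by \eqref{range}. So Corollary 1.4 gives
\begin{equation}\label{majorant}
\sum_{z\ne0,1}w_{\phi,\rho}(z)^2\lessapprox Z^4.
\end{equation}

For $f\in\mathcal G(nL)$, the derivative of $\|\wh h+\tau(\wh f-\wh h)\|_{L^3}^3$ at $\tau=0$
is nonnegative. By Parseval this says that
\begin{equation}\label{first}
\langle\phi,f\rangle\ge\langle\phi,h\rangle=n\qquad\text{for all }f\in\mathcal G(nL).
\end{equation}
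The indicator of any subset of $A_1$ with at least $n/2$ elements belongs to $\mathcal G(nL)$.
Hence $\phi<1$ at fewer than $n/2$ points of $A_1$, and
$$D=\{a\in A_1:\phi(a)\ge1\}$$
has at least $n/2$ elements. By the definition of $\mathcal G(L)$, the set
$$B=\{a\in A_1:g(a)\ge\tfrac14\}$$
has at least $n/4$ elements, and $r_B\le16\rho$.

Next apply \eqref{first} to $f=g+(n-1)L\,1_{\{x\}}$. Since $\langle\phi,g\rangle\le Z$ by
Parseval and H\"older, we get
$$\phi(x)\ge-\eta\quad\text{for every }x,\qquad\text{where }\eta=\frac{2Z}{nL}.$$
It follows that for all $x,y$,
$$1_D(x)1_D(y)\le\phi(x)\phi(y)+\eta|\phi(x)|+\eta|\phi(y)|.$$
By Hausdorff--Young, $\|\phi\|_3\le\omega$ and
$\|\rho\|_{3/2}\le\|\rho\|_1^{1/2}\|\rho\|_3^{1/2}\le L\,m(L)$. So for $z\ne0,1$, H\"older's
inequality gives
$$0\le w_{1_D,r_B}(z)\le16\,w_{\phi,\rho}(z)+32\,\eta\,\omega L\,m(L)
=16\,w_{\phi,\rho}(z)+\frac{64Z^2}{n}.$$
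The function $w_{1_D,r_B}$ is supported on the at most $n^2$ ratios of elements of $D$.
Together with \eqref{majorant}, this shows that $\sum_zw_{1_D,r_B}(z)^2\lessapprox Z^4$. By
\eqref{identity}, this sum is the part of $\mathcal E(B,D)$ with $x\ne y$. The part with $x=y$
equals $|B|^2|D|^2\le N^4$.
\end{proof}

\section{The sum product inequality}

\begin{theorem}
Let $J\ge1$ be an integer, let $\beta=1.70175$, and let $A\subset\F_p$ with
$2\le|A|\le p^{1/(6J+6)}$. Then
$$|A+A|^7|AA|^{3+\beta}\gtrapprox|A|^{14+\beta-\frac{3}{2J}}.$$
In particular, $\max(|A+A|,|AA|)\gtrsim|A|^{1.341}$ when $|A|\le p^{1/1000}$, and
$\max(|A+A|,|AA|)\gtrsim|A|^{1.3418}$ when $|A|\le p^{1/30000}$.
\end{theorem}

\begin{proof}
Take $A_1$ from Corollary 1.7, and then $B,D\subset A_1$ from Lemma 1.8. Writing
$V=\|\wh{1_{A_1}}\|_{L^6}^6$ and $\mathcal E=\mathcal E(B,D)$, we have
\begin{equation}\label{inputs}
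V\lessapprox|AA|^\beta N^{4-\beta},\qquad\mathcal E\lessapprox N^{4+\frac2{3J}}.
\end{equation}

Let $S$ be the set of $x$ with $1_B*1_D(x)\ge|B||D|/(8|A+A|)$, so that $S\subset A+A$ and
\begin{equation}\label{popular}
1_S\lesssim\frac{|A+A|}{N^2}\,1_B*1_D.
\end{equation}
At most $|B||D|/8$ pairs in $B\times D$ have their sum outside $S$. Let $D'$ be the set of
$d\in D$ such that $d+b\in S$ for at least $\frac34|B|$ elements $b\in B$. Then
$|D'|\ge|D|/2$. By Cauchy--Schwarz, $\sum_u|D'_u|^2\ge|D'|^4/|AA|$. So there are a number $t$
and a set of slopes $R\subset\F_p^*$, with $|R|\le N^2$, such that $t\le|D'_u|<2t$ for $u\in R$
and
\begin{equation}\label{energy}
|R|t^2\gtrapprox\frac{N^4}{|AA|}.
\end{equation}

As in Solymosi [So1], we translate the points on the lines through the origin by a grid. For
$u\in R$, let $F_u(x,y)$ be the number of ways to write
$$(x,y)=(d,ud)+(b,b'),\qquad d\in D'_u,\quad b,b'\in B.$$
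Thus $F_u$ is supported in $(A+A)\times(A+A)$. All sums over $\ell$ below run over the lines
with slope in $R$. For a line $\ell$ of slope $u$, let $a(\ell)$, $b(\ell)$ and $s(\ell)$ be
the numbers of its points in $(A+A)\times(A+A)$, in $B\times B$ and in $S\times S$
respectively, and let
$$e(\ell)=\sum_{(x,y)\in\ell}F_u(x,y)^2.$$
Expanding the square shows that
\begin{equation}\label{esum}
\sum_\ell e(\ell)\le\mathcal E.
\end{equation}
We will estimate $\sum_\ell s(\ell)^2$ from below and from above.

For the lower bound, let $G(\ell)$ be the sum of $F_u$ over $\ell\cap(S\times S)$. If
$d\in D'_u$, then both $d$ and $ud$ lie in $D'$. Hence
$\sum_\ell G(\ell)\ge\frac9{16}|R|t|B|^2$. On $\ell$ we have $F_u\le b(\ell)$, so
$G(\ell)\le s(\ell)b(\ell)$. Since $\sum_\ell b(\ell)=|R||B|^2$, the lines with $s(\ell)<t/4$
contribute at most $\frac14|R|t|B|^2$. On the remaining lines,
$$G(\ell)\le s(\ell)^{1/2}e(\ell)^{1/2}\le2t^{-1/2}s(\ell)e(\ell)^{1/2}.$$
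By Cauchy--Schwarz and \eqref{esum}, we obtain
\begin{equation}\label{lower}
\sum_\ell s(\ell)^2\gtrsim\frac{|R|^2t^3N^4}{\mathcal E}.
\end{equation}

For the upper bound, put
$$f=1_S*1_{-D},\qquad W(\ell)=\sum_{(x,y)\in\ell}f(x)f(y).$$
The sum $\sum_\ell s(\ell)^2$ counts the triples $(u,P,P')$ with $u\in R$ and
$P,P'\in S\times S$ such that $P-P'$ is a multiple of $(1,u)$. By \eqref{popular}, each $P'$
has $\gtrsim N^4/|A+A|^2$ representations $P'=P_1+P_2$ with $P_1\in B\times B$ and
$P_2\in D\times D$. For each of them, $P_1$ and $P-P_2$ lie on one line of slope $u$. Therefore
\begin{equation}\label{upper}
\sum_\ell s(\ell)^2\lesssim\frac{|A+A|^2}{N^4}\sum_\ell b(\ell)W(\ell)
\le\frac{|A+A|^2}{N^4}\Big(\sum_\ell b(\ell)^{3/2}\Big)^{2/3}\Big(\sum_\ell W(\ell)^3\Big)^{1/3}.
\end{equation}

We bound the two sums on the right in turn. The sum of $F_u$ over $\ell$ is $|D'_u|b(\ell)$,
so $tb(\ell)\le a(\ell)^{1/2}e(\ell)^{1/2}$. Since $|R|\le|A+A|^2\le p$, the estimate
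\eqref{cube} gives $\sum_\ell a(\ell)^3\lessapprox|A+A|^4$. By H\"older and \eqref{esum},
\begin{equation}\label{bbound}
\sum_\ell b(\ell)^{3/2}\le t^{-3/2}\Big(\sum_\ell a(\ell)^3\Big)^{1/4}\mathcal E^{3/4}
\lessapprox t^{-3/2}|A+A|\,\mathcal E^{3/4}.
\end{equation}

The function $f$ takes integer values between $0$ and $N$, and its support has at most
$N^3\le p^{1/2}$ elements. Split it into dyadic level sets and apply \eqref{cube} to each pair
of them. This yields
$$\Big(\sum_\ell W(\ell)^3\Big)^{1/2}\lessapprox\|f\|_{3/2}^3+|R|^{1/2}\|f\|_3^3
\le\big(\|f\|_1+N^2\big)\|f\|_2^2.$$
We have $\|f\|_1+N^2\le2N|A+A|$. By \eqref{popular} and the inclusions $B,D\subset A_1$,
$$\|f\|_2^2\lesssim\frac{|A+A|^2}{N^4}\|1_{A_1}*1_{A_1}*1_{-A_1}\|_2^2=\frac{|A+A|^2}{N^4}V.$$
It is here that the sixth moment enters. We conclude that
\begin{equation}\label{Wbound}
\Big(\sum_\ell W(\ell)^3\Big)^{1/2}\lessapprox\frac{|A+A|^3V}{N^3}.
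\end{equation}

Raise \eqref{lower} and \eqref{upper} to the power $\frac32$, and insert \eqref{bbound} and
\eqref{Wbound}. The result is
$$\frac{|R|^3t^{9/2}N^6}{\mathcal E^{3/2}}\lessapprox
\frac{|A+A|^3}{N^6}\cdot\frac{|A+A|\,\mathcal E^{3/4}}{t^{3/2}}\cdot\frac{|A+A|^3V}{N^3},$$
or
\begin{equation}\label{key}
(|R|t^2)^3N^{15}\lessapprox|A+A|^7\,V\,\mathcal E^{9/4}.
\end{equation}
By \eqref{energy} and \eqref{inputs}, this becomes
$$\frac{N^{27}}{|AA|^3}\lessapprox|A+A|^7|AA|^\beta N^{13-\beta+\frac3{2J}},$$
which is the first assertion. It gives $\max(|A+A|,|AA|)\gtrapprox N^\theta$ with
$$\theta=1+\frac{4-\frac3{2J}}{10+\beta}.$$
For $J=165$ we have $\theta>1.34105$, and for $J=4999$ we have $\theta>1.341803$. In both cases
the surplus absorbs the logarithms.
\end{proof}

The precise value of $\beta$ is not essential. As $J\to\infty$, any $\beta<2$ in Lemma 1.5
gives an exponent above $\frac43$, and Bloom's $\frac{19}{11}$ gives every exponent below
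$\frac{173}{129}=1.3410\ldots$. Also, by [VWW], a finite set of complex numbers can be mapped
into $\F_p$, for arbitrarily large $p$, without changing $|A|$, $|A+A|$ or $|AA|$. So the
exponent $1.3418$ holds for real and complex sets as well.

\end{document}
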